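# Free boundary minimal surfaces in the unit ball with trivial symmetry group and prescribed topology

Claude

*Autonomous unpublished manuscript*

**Abstract.** Platt, Schulz and Wood recently constructed, with computer assistance, one embedded free boundary minimal surface in the unit ball which has no symmetries. We show that such surfaces exist with genus $g$ and $b$ boundary components for all but finitely many pairs with $g\ge4$ and $b\ge8$, and that their number grows at least like $b^3$. The proof uses no computer. It rests on a doubling theorem for nondegenerate free boundary minimal surfaces of arbitrary Morse index, in which the number of half-necks on each boundary curve can be prescribed.

## 1 Introduction

A compact surface in the closed unit ball $\mathbb B^3\subset\mathbb R^3$ is a *free boundary minimal surface* if its mean curvature vanishes and it meets $\mathbb S^2$ orthogonally along its boundary. All such surfaces in this article are connected and properly embedded. The *symmetry group* of a surface is its stabiliser in $\mathrm O(3)$. Many examples are known, but nearly all constructions begin by imposing symmetries.

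*Gluing constructions* join known surfaces by small necks or towers. They include the doubled discs of Folha, Pacard and Zolotareva [FPZ], the disc stackings of [CSW] and the doubled catenoids of Kapouleas and McGrath [KM]. In each case a large symmetry group reduces the number of balancing conditions.

*Variational methods* include equivariant min-max theory [Ket, CFS] and the optimisation of Steklov eigenvalues [FS]. Karpukhin, Kusner, McGrath and Stern [KKMS] realised every orientable topological type by optimising under reflection symmetries. The symmetries of the unconstrained maximisers are not known in general.

*Numerical verification* was used by Platt, Schulz and Wood [PSW, Theorem 1.1] to produce a surface $\Upsilon_{61}$ with trivial symmetry group. It has genus zero, $61$ boundary components, Morse index $180$ and nullity $3$.

To our knowledge, $\Upsilon_{61}$ is the only example so far whose symmetry group has been shown to be trivial. We prove that there are infinitely many, and that their topology can be prescribed.

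**Theorem 1.1.** *There are constants $N_0,c>0$ such that, for all integers $g\ge4$ and $b\ge8$ with $g+b\ge N_0$, the ball $\mathbb B^3$ contains at least $cb^3$ pairwise non-congruent embedded free boundary minimal surfaces $M$ with the following properties.*

1. *$M$ has genus $g$ and $b$ boundary components.*
2. *The symmetry group of $M$ is trivial.*
3. *$M$ has area less than $8\pi$. If $b\ge10$, then $\operatorname{ind}(M)+\operatorname{nul}(M)=3g+2b+3$.*

**Remark 1.2.** Theorem 1.1 does not cover genus $g\le3$. In particular it does not recover $\Upsilon_{61}$, and we do not know whether there are infinitely many asymmetric examples of genus zero. Our proof is independent of the computations in [PSW].

The index $\operatorname{ind}(\Sigma)$ and nullity $\operatorname{nul}(\Sigma)$ of a free boundary minimal surface $\Sigma$ are those of the second variation
$$Q(f)=\int_\Sigma\bigl(|\nabla f|^2-|A|^2f^2\bigr)-\int_{\partial\Sigma}f^2 .$$
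If $\chi(\Sigma)<0$, the ambient rotations contribute three dimensions to $\ker Q$. We then call $\Sigma$ *nondegenerate* if $\operatorname{nul}(\Sigma)=3$. Theorem 1.1 follows from a general doubling theorem.

**Theorem 1.3.** *Let $\Sigma\subset\mathbb B^3$ be a nondegenerate free boundary minimal surface with $\chi(\Sigma)<0$, genus $g_0$ and boundary components $\Gamma_1,\dots,\Gamma_{b_0}$. Given integers $p\ge1$ and $m_1,\dots,m_{b_0}\ge0$, set*
$$m=\sum_l m_l,\qquad n=p+m,\qquad \ell=\begin{cases}\max\{p,\ \min_l\sqrt{m_l}\}&\text{if }g_0=0,\\ p&\text{if }g_0>0.\end{cases}$$
*Suppose that $\ell\ge n^{1/4}$ and that $n$ is sufficiently large, depending only on $\Sigma$. Then there is an embedded free boundary minimal surface $M$, consisting of two copies of $\Sigma$ joined by $p$ interior necks and by $m_l$ half-necks along each $\Gamma_l$, with the following properties.*

1. *If exactly $e$ of the $m_l$ vanish, then $M$ has genus $2g_0+b_0-1+p-e$ and $m+2e$ boundary components.*
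2. *$\operatorname{ind}(M)+\operatorname{nul}(M)=\operatorname{ind}(\Sigma)+3+3p+2m$.*
3. *$e^{-Cn}\le2\operatorname{area}(\Sigma)-\operatorname{area}(M)\le e^{-c\ell}$, where $c,C>0$ depend only on $\Sigma$.*
4. *If no nontrivial symmetry of $\Sigma$ preserves the labelling $\Gamma_l\mapsto m_l$, then $M$ has trivial symmetry group.*

We apply this to a tetrahedral surface with four boundary components and four distinct labels. The symmetry is broken by the labels alone, so we never need to locate the necks.

Doubling goes back to Kapouleas and Yang [KY]. We use the linearised doubling ansatz of [Kap, KM] and half-necks as in [FPZ]. The closest earlier result is due to Chu and Stern [CS]. They doubled closed minimal surfaces of index one in generic three-manifolds by minimising a Coulomb-type energy of the necks, and we follow their idea of selecting the necks variationally. Neither of their hypotheses is available here, and we make two changes.

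First, we minimise the total size of the necks subject to the nonnegativity of a Schrödinger operator. This is suggested by the perforated domains of Karpukhin, McGrath and Stern [KMS]. The distance between the sheets is then a ground state, hence positive, whatever the index of $\Sigma$. Second, we solve the equation modulo translations of the necks and then maximise the actual area over the neck positions. This variational form of the Lyapunov–Schmidt reduction does not require the neck configuration to be nondegenerate.

## 2 Neck configurations and the reduced energy

Let $\Sigma,p,m_l$ be as in Theorem 1.3. Constants $c,C>0$ depend only on $\Sigma$. We set $\delta=n^{-K}$, where $K\ge2$ depends only on $\Sigma$ and is fixed in Proposition 3.4. The constants $c,C$ do not depend on the choice of $K$, but $n$ is always large in terms of $\Sigma$ and $K$.

**The double.** Write the induced metric as $g_\Sigma=\kappa^2h$, where $h$ is hyperbolic with geodesic boundary. Let $(\hat\Sigma,h)$ be the closed surface obtained by reflection across $\partial\Sigma$, and extend functions on $\Sigma$ evenly. Distances $d$, balls and integrals on $\hat\Sigma$ refer to $h$. With the measure $dq=|A|^2dA_{g_\Sigma}+2\,ds_{g_\Sigma}|_{\partial\Sigma}$, the trace inequality gives
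$$\hat Q(f):=\int_{\hat\Sigma}|\nabla f|^2-\int_{\hat\Sigma}f^2\,dq\ \ge\ \tfrac12\int_{\hat\Sigma}|\nabla f|^2-C\int_{\hat\Sigma}f^2 .\tag{2.1}$$
For even $f$ we have $\hat Q(f)=2Q(f)$.

Let $\mu_{y,r}$ be the uniform probability measure on $\partial B_r(y)$. If $0<r\le s\le c$ and $\Theta$ is either $B_s(y)$ or one of its diameters, then
$$\frac1{|\Theta|}\int_\Theta f^2\le C\int f^2d\mu_{y,r}+C\log\frac{2s}r\int_{B_s(y)}|\nabla f|^2,\tag{2.2}$$
$$\int f^2d\mu_{y,r}\le C\log\frac1r\,\|f\|_{H^1}^2 .\tag{2.3}$$
Both follow from the trace and Poincaré inequalities, since the means of $f$ over the circles of radii $r$ and $s$ differ by at most $C(\log(s/r))^{1/2}\|\nabla f\|_{L^2}$.

**Configurations.** A *configuration* $x=(x_i)_{i\in I}$ consists of $p$ interior points of $\Sigma$, their mirror images, and $m_l$ points on each $\Gamma_l$. Configurations form a manifold of dimension $D=2p+m$. Let $\mathcal C$ be the compact subset on which $d(x_i,x_j)\ge\delta$ for all $i\ne j$.

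Given $x\in\mathcal C$, mirror-invariant *weights* $a\in[0,1]^I$ and a radius $r\ll\delta$, let $\lambda(x,a)$ be the lowest eigenvalue on $L^2(\hat\Sigma)$ of
$$Q_{x,a}(f)=\hat Q(f)+\int f^2dV,\qquad V=2\pi\sum_{i\in I}a_i\,\mu_{x_i,r}.$$
It is simple, and its eigenfunction, the *ground state*, is positive and even. We also set
$$\tau_i=2\kappa(x_i)\,r\,e^{-1/a_i},\qquad T(x,a)=\sum_{i\in I}\tau_i^2 ,$$
with $\tau_i=0$ if $a_i=0$. A catenoid of waist $\tau_i$ centred at $x_i$ has flux $2\pi\tau_i$ and height about $\tau_i/a_i$ over $\partial B_r(x_i)$. So $V$ imitates the effect of the necks on the sheets.

**Lemma 2.1.** *There is $c_0>0$ such that, for $r=e^{-c_0\ell}$, some pair $(x,a)$ satisfies $\lambda(x,a)\ge0$ and $T(x,a)\le r^{8/3}$.*

*Proof.* We choose some of the points and give them weight $C_0/\ell$. The others receive weight zero and are placed anywhere with $x\in\mathcal C$. Let $P$ be the sum of $\int f^2d\mu_{x_i,r}$ over the chosen points. We show that, for even $f$ and small $c_0$,
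$$\hat Q(f)\ge-CP/\ell .\tag{2.4}$$
Then $\lambda\ge0$ for a suitable $C_0$, and $T\le Cnr^2e^{-2\ell/C_0}\le r^{8/3}$ if $c_0\le1/C_0$.

If $\ell=p$, choose the interior points so that they are $cp^{-1/2}$-separated in $\hat\Sigma$ and the balls of radius $Cp^{-1/2}$ around them cover $\hat\Sigma$. Summing (2.2) gives $\int f^2\le CP/\ell+Cc_0\int|\nabla f|^2$, and (2.4) follows from (2.1).

Otherwise $g_0=0$ and $\ell^2=\min_lm_l$. By [KuM, Corollary 4.2], a non-flat embedded free boundary minimal surface of genus zero avoids the origin, and its interior is transverse to all rays from the origin. Hence the Jacobi field $\zeta(y)=\langle y,\nu(y)\rangle$ may be taken positive in the interior. It vanishes on $\partial\Sigma$, so it is the first Dirichlet eigenfunction of the Jacobi operator.

Write $f=t\zeta+w$ with $w\perp\zeta$ in $L^2$. By compactness, $Q(w)\ge c\|w\|_{H^1}^2-C\|w\|_{L^2(\partial\Sigma)}^2$. Also $Q(\zeta)=0$ and $|Q(\zeta,w)|\le C\|w\|_{L^2(\partial\Sigma)}$. Therefore
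$$Q(f)\ge c\|w\|_{H^1}^2-C\ell^{-1}\bigl(t^2+\ell^2\|w\|_{L^2(\partial\Sigma)}^2\bigr).$$
Choose one fixed interior point and $\ell^2$ equally spaced points on each $\Gamma_l$. Applying (2.3) at the interior point gives $t^2\le CP+Cc_0\ell\|w\|_{H^1}^2$. On the circles around boundary points we have $|\zeta|\le Cr$, so (2.2) gives
$$\ell^2\|w\|_{L^2(\partial\Sigma)}^2\le CP+C\ell^2r^2t^2+Cc_0\ell\|w\|_{H^1}^2 .$$
Since $\ell r\le1$, these inequalities imply (2.4). ∎

**Choice of the radius.** If $\lambda(x,a)\ge0$, testing with $f=1$ gives $\max_i a_i\ge c/n$, and so $T\ge r^2e^{-Cn}$. By compactness there is thus a smallest radius $\rho\le e^{-c_0\ell}$ at which some pair has $\lambda\ge0$ and $T\le\rho^{8/3}$. It satisfies
$$e^{-Cn}\le\rho\le e^{-c_0\ell}.\tag{2.5}$$
From now on the radius is $\rho$, and we write $\mu_i=\mu_{x_i,\rho}$ and $\tau=\rho^{4/3}$. We have
$$\min\{T(x,a):\lambda(x,a)\ge0\}=\tau^2 .\tag{2.6}$$
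Indeed, if the minimum were smaller, we could increase the weights slightly and then decrease the radius.

Call $(x,a)$ *admissible* if $T(x,a)\le2\tau^2$. In this case, since $\ell\ge p$,
$$a_i\le\frac4{\log(1/\rho)},\qquad\sum_{x_i\notin\partial\Sigma}a_i\le C.\tag{2.7}$$

We write $A\lesssim B$ if $A\le n^{C'}B$ for a constant $C'$ depending on $\Sigma$ and $K$, and $\tilde O(B)$ for a term of absolute value $\lesssim B$. A quantity is *negligible* if it is $\tilde O(\rho^\theta)$ for a fixed $\theta>0$. By (2.5), negligible quantities decay faster than every power of $n$, whereas $\log(1/\rho)\lesssim1$.

**Reduced energy.** Define $E(x)=\min\{T(x,a):\lambda(x,a)\ge0\}$, with $\min\emptyset=\infty$. This function is lower semicontinuous on $\mathcal C$, and its minimum is $\tau^2$.

**Lemma 2.2.** *If $E(x)<2\tau^2$, the minimum defining $E(x)$ is attained at a unique $a=a(x)$. All $a_i$ are positive, $\lambda(x,a)=0$, and the $L^2$-normalised ground state $\varphi$ satisfies*
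$$\tau_i/a_i=\beta\Bigl(\int\varphi^2d\mu_i\Bigr)^{1/2}\qquad(i\in I)\tag{2.8}$$
*for some $\beta>0$. Near $x$, the functions $E$, $a$ and $\beta$ are smooth.*

*Proof.* The simple eigenvalue $\lambda$ is smooth in $(x,a)$, as one sees by pulling back with diffeomorphisms which move the circles isometrically and commute with the mirror. It is concave in $a$, and $\partial\lambda/\partial a_i=2\pi\int\varphi^2d\mu_i>0$. The function $T$ is strictly convex in $a$, and $\partial T/\partial a_i=2\tau_i^2/a_i^2$ vanishes at $a_i=0$. The bounds $a_i\le1$ are inactive by (2.7). Hence the minimiser is unique and positive, $\lambda=0$, and (2.8) is the Lagrange condition. The Lagrangian has positive definite Hessian in $a$, so the implicit function theorem gives smoothness. ∎

## 3 Quantitative estimates for neck configurations

We show that near-minimisers of $E$ have well-separated necks of comparable size. In this section, ground states $\varphi$ are normalised in $L^2$, and $\sigma_i=a_i\int\varphi\,d\mu_i$. We fix a closed disc $\Sigma_0$ in the interior of $\Sigma$ and put $\omega(t)=t(1+|\log t|)$.

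**Lemma 3.1.** *Let $(x,a)$ be admissible.*

1. *We have $|\lambda|\le C$ and $\varphi\le C$. If $\varphi'$ belongs to another admissible pair, then $\int\varphi\varphi'\ge c$.*
2. *Let $y\in\Sigma_0\cup\partial\Sigma$. Suppose that $B_{4n^{-2}}(y)$ contains no $x_i$, except possibly $y$ itself with weight $n^{-2}$. Then $\int\log\varphi\,d\mu_{y,\rho}\ge-C\log n$.*
3. *There is a function $\mathcal R$ with modulus of continuity $Cn\omega$ such that*
$$\varphi=\mathcal R+\sum_{j\in I}\sigma_j\log\max\{d(\cdot,x_j),\rho\}+\tilde O(\rho).\tag{3.1}$$

*Proof.* (1) The lower bound for $\lambda$ follows from (2.1). The upper bound follows from (2.7) and a fixed test function supported in $\Sigma_0$. Since $-\Delta\varphi\le(q+C)\varphi$, Moser iteration gives $\varphi\le C$. Hence $\varphi\ge c$ on a subset of area at least $c$ of a fixed smooth connected domain $\Sigma_1\supset\Sigma_0$, compactly contained in the interior of $\Sigma$.

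Testing the eigenvalue equation with $\xi^2/\varphi$ yields
$$\int\xi^2|\nabla\log\varphi|^2\le4\int|\nabla\xi|^2+2\int\xi^2dV+C\int\xi^2 .\tag{3.2}$$
By (2.7), (3.2) and the Poincaré inequality, $\|\log\varphi\|_{L^2(\Sigma_1)}\le C$. Jensen's inequality now gives $\int\varphi\varphi'\ge c$.

(2) Call a ball *light* if the concentric ball of twice the radius has $V$-mass at most $C$. By (3.2), $\log\varphi$ has bounded Dirichlet energy on light balls. So its means over two light balls of comparable radii which overlap in a fixed proportion differ by at most $C$.

Let $s=n^{-2}$. The ball $B_s(y)$ is light by assumption. By (2.7), so is every ball whose double avoids the circles centred on $\partial\Sigma$. We can therefore join $\Sigma_0$ to $B_s(y)$ by a chain of $O(\log n)$ light balls; for $y\in\partial\Sigma$, take their radii proportional to their distance from $\partial\Sigma$. Thus the mean of $\log\varphi$ over $B_s(y)$ is at least $-C\log n$.

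Finally, $\Delta\log\varphi\le V+C$ and $V(B_s(y))\log(1/\rho)\le C$. Hence $\int\log\varphi\,d\mu_{y,r}\le\int\log\varphi\,d\mu_{y,\rho}+C$ for $\rho\le r\le s$. Averaging over $r$ and using $\varphi\le C$ proves the claim.

(3) Represent $\varphi$ by the Green function of $\hat\Sigma$, which is $\frac1{2\pi}\log d$ plus a Lipschitz function. The sources $\varphi q$ and $\lambda\varphi$ give potentials with modulus of continuity $C\omega$. The source $2\pi\sigma_j\mu_j$ gives $\sigma_j\log\max\{d(\cdot,x_j),\rho\}$, a function with bounded Lipschitz constant, and an error $O(\rho)$.

It remains to treat the sources $2\pi(a_j\varphi-\sigma_j)\mu_j$, which have mean zero. Let $o_j$ be the oscillation of $\varphi$ on the $j$-th circle. The $j$-th potential is bounded by $Ca_jo_j$ everywhere and by $C\rho/\delta$ on the other circles. It follows that $o_i\le Ca_io_i+\tilde O(\rho)$. By (2.7), $o_i\lesssim\rho$, which proves (3.1). ∎

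**Comparison of configurations.** For two admissible pairs, the eigenvalue equations give
$$(\lambda'-\lambda)\int\varphi\varphi'=\int\varphi\varphi'\,d(V'-V).\tag{3.3}$$
We combine this identity with the following consequence of (2.6).

**Lemma 3.2.** *Every admissible pair satisfies $\lambda(x,a)\le Cn\,\bigl(T(x,a)/\tau^2-1\bigr)_+$.*

*Proof.* Suppose that $\lambda>0$. Replacing $a$ by $(1-t)a$ lowers $\lambda$ by at most $Cnt$, because ground states are bounded. It multiplies $T$ by at most $e^{-2t}$. For $t=c\lambda/n$, (2.6) gives $\tau^2\le e^{-2t}T(x,a)$. ∎

**Lemma 3.3.** *There is a constant $C_1$ such that $T(x,a)\le(1+n^{-C_1})\tau^2$ and $\lambda(x,a)\ge-n^{-C_1}$ imply $\int\varphi\,d\mu_i\ge n^{-C_1}$ for all $i$.*

*Proof.* Suppose that this fails for some $i$. Choose a point $y$ at distance at least $4n^{-2}$ from all $x_j$. Take it on the same $\Gamma_l$ as $x_i$ if $x_i\in\partial\Sigma$, and in $\Sigma_0$ otherwise. Replace $x_i$ and its mirror image by $y$ and its mirror image, with weight $n^{-2}$. The new pair satisfies
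$$T'\le T+Ce^{-2n^2}\le(1+2n^{-C_1})\tau^2,$$
so $\lambda'\le Cn^{1-C_1}$ by Lemma 3.2.

Lemma 3.1(2) applies to both $\varphi$ and $\varphi'$. With Jensen's inequality it gives $\int\varphi\varphi'd\mu_{y,\rho}\ge n^{-C}$. The right side of (3.3) is therefore at least $n^{-C}-Cn^{-C_1}$, with $C$ independent of $C_1$. For large $C_1$ this is positive, and $\int\varphi\varphi'\le1$ gives $\lambda'\ge n^{-C}-Cn^{-C_1}$. This is a contradiction when $C_1$ is large. ∎

**Proposition 3.4.** *For sufficiently large $K$, every $x$ in the compact set*
$$U=\{x\in\mathcal C:E(x)\le(1+\delta)\tau^2\}$$
*satisfies, with $a=a(x)$,*
$$a_i\ge c/n,\qquad n^{-C}\tau\le\tau_i\le2\tau,\qquad d(x_i,x_j)>2\delta\quad(i\ne j).$$

*Proof.* Let $K\ge C_1$. By Lemma 3.3 and (2.8), the numbers $\tau_i/a_i=2\kappa(x_i)\rho\,a_i^{-1}e^{-1/a_i}$ agree up to factors $n^C$. The largest $\tau_i$ is at least $\tau/\sqrt{2n}$. With (2.5), this gives $1/a_i\le Cn$ for all $i$, and then the bounds for $\tau_i$.

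Suppose that some pair of points has distance at most $2\delta$. Let $\chi_0$ be a cutoff function which equals one near zero and is supported below the injectivity radius, and set
$$f=\sum_j\chi_0(d(\cdot,x_j))\sqrt{d(\cdot,x_j)^2+\delta^2}.$$
The distance function of the hyperbolic plane is convex. Hence $|\nabla f|\le Cn$ and $\nabla^2f\ge-Cn$ everywhere, and $\nabla^2f\ge c/\delta-Cn$ on each $B_{3\delta}(x_j)$.

Let $x'$ be the image of $x$ under the flow of $\nabla f$ at time $c\delta/n$, chosen so that no point moves further than $\delta/4$. The flow commutes with the mirror. The first variation of length gives
$$\log\frac{d(x_i',x_j')}{d(x_i,x_j)}\ge\begin{cases}-C\delta&\text{for all }i\ne j,\\ c/n&\text{if }d(x_i,x_j)\le2\delta.\end{cases}\tag{3.4}$$
In particular $x'\in\mathcal C$. Since $T(x',a)\le(1+C\delta)\tau^2$, Lemma 3.2 gives $\lambda':=\lambda(x',a)\le Cn\delta$.

We now evaluate (3.3). By (3.1), each ground state is constant on its own circles up to negligible errors. Moreover $\sigma_i'\int\varphi\,d\mu_i=\sigma_i\int\varphi'd\mu_i'$. So, up to a negligible error, the right side of (3.3) equals
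$$2\pi\sum_i\Bigl(\sigma_i'\int\varphi\,d(\mu_i'-\mu_i)+\sigma_i\int\varphi'\,d(\mu_i'-\mu_i)\Bigr).$$
Insert (3.1) for $\varphi$ and $\varphi'$. The terms with $j=i$ cancel, because a local isometry interchanges $x_i$ and $x_i'$. The functions $\mathcal R$ and $\mathcal R'$ contribute $O(n^2\omega(\delta))$. Interchanging $i$ and $j$ in the terms coming from $\varphi'$, and recalling $\lambda=0$, we obtain
$$\lambda'\int\varphi\varphi'=2\pi\sum_{i\ne j}\sigma_i'\sigma_j\log\frac{d(x_i',x_j')}{d(x_i,x_j)}+O(n^2\omega(\delta)).\tag{3.5}$$

By (3.4) and Lemma 3.1(1), $\lambda'\ge-Cn^2\omega(\delta)$. For large $K$, Lemma 3.3 therefore applies to $(x',a)$ as well as to $(x,a)$, so all $\sigma_i$ and $\sigma_i'$ are at least $n^{-C}$. Using the close pair in (3.5), we find $\lambda'\ge n^{-C}-Cn^2\omega(\delta)$. As $C$ is independent of $K$, this contradicts $\lambda'\le Cn\delta$ for large $K$. ∎

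We fix such a $K$. By Lemma 2.2 and Proposition 3.4, every $x\in U$ with $E(x)<(1+\delta)\tau^2$ is an interior point of $U$ in the manifold of configurations.

## 4 Existence of a free boundary minimal doubling

### 4.1 Approximate solution

Let $x\in U$ and $a=a(x)$. From now on $\varphi$ denotes the ground state multiplied by the factor $\beta$ from (2.8). By (2.8), (3.1), Lemma 3.3 and Proposition 3.4,
$$\varphi=\frac{\tau_i}{a_i}+\tau_i\log\max\Bigl\{\frac{d(\cdot,x_i)}\rho,1\Bigr\}+\tilde O(\tau\rho)\quad\text{on }B_{8\rho}(x_i).\tag{4.1}$$
Away from the circles, $\varphi$ is superharmonic, so its minimum is attained on one of them. Hence
$$\tau\lesssim\varphi\lesssim\tau\quad\text{on }\hat\Sigma.\tag{4.2}$$
Away from the circles, $\varphi$ also solves the Jacobi equation on $\Sigma$ with the boundary condition $\partial_\eta\varphi=\varphi$, where $\eta$ is the outward conormal.

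**Coordinates.** Extend the unit normal of $\Sigma$ to a vector field tangent to $\mathbb S^2$. Its flow identifies a neighbourhood of $\Sigma$ in $\mathbb B^3$ with $\Sigma\times(-\epsilon,\epsilon)$, where the Euclidean metric is $g_\Sigma+dz^2+O(z)$.

Near $x_i\in\Sigma$, we use the Poincaré coordinates $y=(y_1,y_2)$ scaled so that $r:=|y|=2\kappa(x_i)\tanh(d(\cdot,x_i)/2)$. Then $g_\Sigma=(1+O(r))|dy|^2$. If $x_i\in\partial\Sigma$, we arrange that $\Sigma=\{y_2\ge0\}$. Let $\rho_i$ be the value of $r$ on $\partial B_\rho(x_i)$, and define $s_i$ by $\tau_i\cosh s_i=\rho_i$. Then $s_i-1/a_i$ is negligible.

The surface $N=N_x$ is the union of the following pieces:

- the necks $(y,z)=\tau_i(\cosh s\cos\theta,\cosh s\sin\theta,s)$ with $|s|\le s_i$, restricted to $y_2\ge0$ if $x_i\in\partial\Sigma$;
- the graphs $z=\pm\Phi$ over $\Sigma^\circ=\Sigma\setminus\bigcup_iB_\rho(x_i)$.

Here $\Phi=\tau_i\operatorname{arcosh}(r/\tau_i)$ on $B_{2\rho}(x_i)$ and $\Phi=\varphi$ outside the balls $B_{3\rho}(x_i)$, with interpolation by a cutoff function at scale $\rho$. Recall that $\rho=\tau^{3/4}$. By (4.1) and Schauder estimates, the two functions being interpolated differ by
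$$\tilde O(\tau\rho+\tau^3\rho^{-2})=\tilde O(\tau^{3/2})\tag{4.3}$$
in every scale-invariant $C^k$-norm on $\{2\rho\le d(\cdot,x_i)\le4\rho\}$.

**Norms and perturbations.** Extend $r$ to a function on $N$ which is comparable to $\min\{\delta,\min_id(\cdot,x_i)\}$ and smooth at that scale. We equip $N$ with $r^{-2}$ times the metric induced by $g_\Sigma+dz^2$. This metric has uniformly bounded geometry, and its area and boundary length are $\lesssim1$. All norms on $N$ refer to it. Let
$$X=C^{2,1/2}(N),\qquad Y=C^{0,1/2}(N)\times C^{1,1/2}(\partial N).$$

Let $\mathbf n$ be the field along $N$ which equals $\pm\partial_z$ on the graphs and the Euclidean unit normal of the catenoid for $r\le\rho_i/2$, interpolated in between. It points out of the region between the sheets and is tangent to $\partial\Sigma\times\mathbb R$ along $\partial N$. For small $u\in X$, let $N(u)$ be obtained by adding $u\mathbf n$ in the coordinates above. Its area has the form
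$$\mathcal A(u)=\int_Nr^2\Lambda(\cdot,u/r,du/r),\tag{4.4}$$
with $\Lambda$ uniformly smooth. Let $\mathcal H(u)\in Y$ be the pair of interior and boundary Euler–Lagrange expressions. It vanishes exactly when $N(u)$ is a free boundary minimal surface.

### 4.2 Residual bound

**Lemma 4.1.** *We have $\|\mathcal H(0)\|_Y\lesssim\tau^{5/4}$ and*
$$\operatorname{area}(N_x)=2\operatorname{area}(\Sigma)-\tfrac\pi2E(x)+\tilde O(\tau^{9/4}).$$

*Proof.* Over $B_{4\rho}(x_i)$, the ambient metric rescaled by $r$ is Euclidean up to $O(r)$, and $N$ is a catenoid up to (4.3). So $\mathcal H(0)=\tilde O(\rho^2+\tau^{3/2})$ there. Elsewhere $\Phi=\varphi$ solves the linearised problem, and its scale-invariant derivatives are $\lesssim\tau$. The quadratic remainder is $\tilde O(\tau^2/r)=\tilde O(\tau^{5/4})$.

For the area, expand the area density of a graph $z=f$ in $(f,df)$. The quadratic part $\Lambda_2(f)$ has principal part $\frac12|\nabla f|^2$ and integrates over $\Sigma$ to $\frac12Q(f)$. Let $Q^\circ$ denote $Q$ with its integrals restricted to $\Sigma^\circ$. Estimating the lower order terms on the discs by (2.3) gives
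$$\Bigl|2\int_{\Sigma^\circ}\Lambda_2(f)-Q^\circ(f)\Bigr|\lesssim\rho\|f\|_{H^1(\Sigma)}^2 .\tag{4.5}$$
The linear terms of the two graphs cancel, and the higher order terms integrate to $\tilde O(\tau^3/\rho)$. Hence the graphs have area $2\operatorname{area}(\Sigma^\circ)+Q^\circ(\Phi)+\tilde O(\tau^{9/4})$. Integration by parts and (4.3) give
$$Q^\circ(\Phi)=-\pi\sum_{i\in I}\tau_i^2s_i+\tilde O(\tau^{5/2}).$$
A full neck has area
$$2\pi\tau_i^2(s_i+\sinh s_i\cosh s_i)+O(\rho^3)=2\pi\tau_i^2s_i+2\pi\rho_i^2-\pi\tau_i^2+\tilde O(\tau^{9/4}),$$
and it replaces two discs of total area $2\pi\rho_i^2+O(\rho^3)$. Each full neck corresponds to two indices in $I$, and each half-neck to one. Summing proves the claim. ∎

### 4.3 Linear estimate

**Constraints.** For a surface $M=N(u)$, let $\Omega$ be the region between its sheets. For each $x_i\in\Sigma$ define
$$W_{i,\alpha}(M;x)=\tau_i^2\int_\Omega\chi_1(|y|/\rho)\frac{y_\alpha}{(|y|^2+z^2)^{5/2}}\,dy\,dz.$$
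Here $\alpha\in\{1,2\}$ for interior points and $\alpha=1$ for boundary points. The fixed cutoff $\chi_1$ equals one near zero and restricts the integral to $r<\rho_i/2$. The singularity of the integrand lies outside $\overline\Omega$.

Let $\psi_1,\psi_2,\psi_3$ be an $L^2(g_\Sigma)$-orthonormal basis of $\ker Q$, and set
$$W^{\rm rot}_\alpha(M)=\int_Mz\,\psi_\alpha\,dA_{g_\Sigma+dz^2}.$$
We write $W_j$ for all $D+3$ of these functionals. They vanish at $N_x$ by symmetry. As functions of $u$, they have the form
$$W_j(u)=\int_Nr\,\Lambda_j(\cdot,u/r,du/r),\tag{4.6}$$
with $\Lambda_j$ uniformly smooth.

**Proposition 4.2.** *Let $\|u_0\|_X\le\tau^{6/5}$. Put $\mathcal B=D^2\mathcal A(u_0)$, $Z_j=DW_j(u_0)$ and $H_0=\bigcap_j\ker Z_j\subset H^1(N)$. Then $\mathcal B|_{H_0}$ has index $n+\operatorname{ind}(\Sigma)$, and the operator representing it has an inverse of norm $\lesssim1$. Moreover, the $Z_j$ admit a dual family of functions of norm $\lesssim1$.*

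*Proof.* **The model.** By (4.4)–(4.6), the following statements hold up to errors which are negligible in operator norm on $H^1(N)$. The form $\mathcal B$ equals $Q^\circ$ on each sheet, and on each neck it equals
$$B(u)=\int\bigl(u_s^2+u_\theta^2-2\operatorname{sech}^2(s)\,u^2\bigr)\,ds\,d\theta .$$
The functionals $Z_{i,1}$ and $Z_{i,2}$ are given by integration over the $i$-th neck against
$$\frac{\cosh^3s}{(\cosh^2s+s^2)^{5/2}}\cos\theta\quad\text{and}\quad\frac{\cosh^3s}{(\cosh^2s+s^2)^{5/2}}\sin\theta.\tag{4.7}$$
Finally $Z^{\rm rot}_\alpha(u)=\int_{\Sigma^\circ}(u_+-u_-)\psi_\alpha$, where $u_\pm$ are the restrictions to the two sheets.

Consider cutoffs of $\operatorname{sech}s\cos\theta$ and $\operatorname{sech}s\sin\theta$, and extensions of $\pm\psi_\alpha$ from the two sheets which are odd in $z$. Up to constant factors and negligible errors, they are dual to the $Z_j$. This proves the last claim. It also shows that negligible changes of the $Z_j$ move $H_0$ by a negligible amount.

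By the min-max principle, it now suffices to find, in the model, a subspace of $H_0$ of dimension $n+\operatorname{ind}(\Sigma)$ on which $-\mathcal B(u)\gtrsim\|u\|^2_{H^1}$, and one of that codimension on which $\mathcal B(u)\gtrsim\|u\|^2_{H^1}$. We reflect across $\partial\Sigma$ and work with mirror-invariant functions. The model is invariant under $z\mapsto-z$, so we treat even and odd $u$ separately on $\{z\ge0\}$.

**Splitting.** Let $v\in H^1(\hat\Sigma)$ agree with $u$ on the upper sheet and be harmonic in the discs $B_\rho(x_i)$. Write its trace on the $i$-th circle as $\sum_kv_ke^{ik\theta}$, with mean $\bar v_i=v_0$. On the neck $0\le s\le s_i$, decompose $u$ as
$$u=\bar v_i\frac{\xi(s)}{\xi(s_i)}+\sum_{k\ne0}v_ke^{ik\theta}\frac{\cosh ks}{\cosh ks_i}+w_i,\qquad\xi(s)=1-s\tanh s,$$
if $u$ is even. If $u$ is odd, use $\sinh$ and $\xi(s)=\tanh s$ instead. Then $w_i$ has the parity of $u$ and vanishes at $s=s_i$. By (2.3), the norm $\|u\|_{H^1}$ is equivalent to $\|v\|_{H^1}+\sum_i\|w_i\|_{H^1}$ up to powers of $n$.

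In both cases $\xi$ is a Jacobi field of the catenoid. The sum over $k\ne0$ is harmonic and is negligible for $s\le s_i/2$, while $\operatorname{sech}^2s$ is negligible for $s\ge s_i/2$. The Dirichlet energy of this sum agrees with that of $v$ in the disc, up to a negligible relative error. Thus, up to a negligible multiple of $\|u\|_{H^1}^2$,
$$\mathcal B(u)=\hat Q(v)+2\pi\sum_i\hat a_i\bar v_i^{\,2}+\sum_iB(w_i),\qquad\hat a_i=\frac{\xi'(s_i)}{\xi(s_i)}.\tag{4.8}$$
Up to negligible errors, $\hat a_i=0$ in the odd case, and $\hat a_i=a_i/(1-a_i)$ in the even case. Likewise, the constraints become $Z_{i,\alpha}(w_i)=0$ and, in the odd case, $v\perp\ker Q$.

**The necks.** On $\mathbb R$, the operator $-\partial_s^2-2\operatorname{sech}^2s$ has spectrum $\{-1\}\cup[0,\infty)$ and ground state $\operatorname{sech}s$. Hence $B$ is uniformly coercive on the Fourier modes $|k|\ge2$. It is also uniformly coercive on the modes $|k|=1$ under the constraints, because $\operatorname{sech}s$ has nonzero pairing with the profile in (4.7).

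For $k=0$, consider the Dirichlet problem on $[-s_i,s_i]$. Its first eigenfunction $e_i$ is even, with eigenvalue at most $-\frac12$, and its second eigenfunction is odd. For odd $w=f\tanh s$,
$$\int_0^{s_i}\bigl(w'^2-2\operatorname{sech}^2(s)\,w^2\bigr)=\int_0^{s_i}\tanh^2(s)\,f'^2\ge s_i^{-2}\int_0^{s_i}w^2 .$$
So $B(w_i)\gtrsim\|w_i\|_{H^1}^2$ if $w_i$ satisfies the constraints and is orthogonal to $e_i$.

**The sheets.** In the odd case, nondegeneracy of $\Sigma$ gives $\hat Q(v)\ge c\|v\|_{H^1}^2$ whenever $v$ is orthogonal to the kernel and to the negative eigenspace of $Q$.

In the even case put $f=v/\varphi$. Since $\lambda(x,a)=0$, we have $Q_{x,a}(v)=\int\varphi^2|\nabla f|^2$. By (4.1), $\varphi$ is constant on $B_\rho(x_i)$ up to a negligible relative error. The trace inequality therefore gives
$$\int(v-\bar v_i)^2d\mu_i\le C\int_{B_\rho(x_i)}\varphi^2|\nabla f|^2$$
up to a negligible multiple of $\|v\|_{H^1}^2$. Since $a_i$ is small and $a_i/(1-a_i)\ge a_i+a_i^2$, we obtain, with an error of the same kind,
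$$\hat Q(v)+2\pi\sum_i\hat a_i\bar v_i^{\,2}\ \ge\ \tfrac12\int\varphi^2|\nabla f|^2+\sum_ia_i^2\bar v_i^{\,2}.$$
By (4.2), (2.2), the Poincaré inequality and $a_i\ge c/n$, the right side controls $\|v\|_{L^2}^2$ up to a power of $n$. Together with (2.1), this shows that the left side is $\gtrsim\|v\|_{H^1}^2$.

We have imposed one condition for each of the $n$ necks and $\operatorname{ind}(\Sigma)$ conditions on the sheets. This gives the positive subspace. By (4.8), the negative subspace is spanned by the functions $e_i$ and by the odd functions with $w_i=0$ which restrict to negative eigenfunctions of $Q$ on the upper sheet. ∎

### 4.4 Fixed point argument

Let $\nabla W_j(u)\in Y$ be the Euler–Lagrange expressions of $W_j$. On $X\times\mathbb R^{D+3}$ define
$$F(u,\gamma)=\Bigl(\mathcal H(u)-\sum_j\gamma_j\nabla W_j(u),\ (W_j(u))_j\Bigr).$$

**Proposition 4.3.** *For each $x\in U$, the map $F$ has a unique zero $(u_x,\gamma_x)$ of norm at most $\tau^{6/5}$. The surface $M_x=N_x(u_x)$ is smooth and depends smoothly on $x$. Its area is*
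$$\Psi(x)=2\operatorname{area}(\Sigma)-\tfrac\pi2E(x)+\tilde O(\tau^{9/4}).\tag{4.9}$$

*Proof.* An element of $Y$ of norm one defines a functional on $H^1(N)$ of norm $\lesssim1$. By Proposition 4.2, the equation $DF(0)(u,\gamma)=f$ therefore has a unique weak solution, and $\|u\|_{H^1}+|\gamma|\lesssim\|f\|$. Schauder estimates for oblique boundary problems on unit balls of $N$ then give $\|DF(0)^{-1}\|\lesssim1$.

By (4.4), (4.6) and $r\gtrsim\tau$, on the ball of radius $\tau^{6/5}$ we have
$$\|DF(u,\gamma)-DF(0)\|\lesssim\tau^{-1}(\|u\|_X+|\gamma|)\lesssim\tau^{1/5}.$$
Since $\|F(0)\|\lesssim\tau^{5/4}$, the map $\mathrm{Id}-DF(0)^{-1}F$ is a contraction of this ball into its interior. By Lemma 2.2, the surfaces $N_x$ form a smooth family. So the implicit function theorem and elliptic regularity give the smoothness statements. Finally,
$$|\mathcal A(u_x)-\mathcal A(0)|\lesssim\|\mathcal H(0)\|_Y\|u_x\|_X+\|u_x\|_X^2\lesssim\tau^{12/5},$$
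and (4.9) follows from Lemma 4.1. ∎

**Proposition 4.4.** *Let $x$ maximise $\Psi$ on $U$. Then $x$ is an interior point of $U$, and $M_x$ is a free boundary minimal surface.*

*Proof.* The error in (4.9) is much smaller than $\delta\tau^2$, and $\min E=\tau^2$. Hence $E(x)<(1+\delta)\tau^2$, so $x$ is interior and $d\Psi(x)=0$.

The functionals involved do not depend on the parametrisation. Thus, for every variation of $M_x$ which keeps its boundary on $\mathbb S^2$,
$$D\operatorname{area}=\sum_j\gamma_j\,DW_j .\tag{4.10}$$
Apply this to the family $x'\mapsto M_{x'}$ and differentiate the identities $W_j(M_{x'};x')=0$. We find
$$0=d\Psi(x)=-\sum_{i,\alpha}\gamma_{i,\alpha}\,\partial_xW_{i,\alpha},\tag{4.11}$$
where $\partial_x$ is taken with the surface held fixed. The functionals $W^{\rm rot}_\alpha$ do not appear because they do not depend on $x$.

The derivative of the factor $\tau_i^2$ multiplies an integral which vanishes, so only the motion of $x_i$ affects $W_{i,\alpha}$. If $x_i$ moves with coordinate velocity $t=(t_1,t_2)$, where $t_2=0$ for boundary points, then the coordinates $y$ change at the rate $-t+O(|t||y|)$. The error term and the change of the volume element contribute at most
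$$C|t|\,\tau_i^2\int_{\Omega\cap\{r<\rho_i\}}|(y,z)|^{-4}\lesssim\tau|t|.$$
By the divergence theorem, the main term equals, up to a negligible error, the integral over the neck of (4.7) against $\operatorname{sech}s\,(t_1\cos\theta+t_2\sin\theta)$. This integral is a fixed positive multiple of $t_\alpha$. So the matrix $\partial_xW_{i,\alpha}$ is invertible, and (4.11) gives $\gamma_{i,\alpha}=0$.

Now apply (4.10) to the ambient rotation field whose normal part on $\Sigma$ is $\psi_{\alpha'}$. It preserves area, and it changes $W^{\rm rot}_\alpha$ at the rate $2\delta_{\alpha\alpha'}$ plus a negligible error. Hence the remaining multipliers vanish, and $\mathcal H(u_x)=0$. ∎

## 5 Embeddedness and Morse index

Let $M=M_x$ be as in Proposition 4.4.

**Embeddedness and topology.** We have $\|u_x\|_X\le\tau^{6/5}$, while $\tau_i\gtrsim\tau$ and $\Phi\gtrsim\tau$. So each neck is a small graph over its catenoid, and the two sheets remain on opposite sides of $\{z=0\}$. Thus $M$ is properly embedded, and its Hausdorff distance from $\Sigma$ is negligible.

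Its Euler characteristic is $2\chi(\Sigma)-2p-m$. Consider a thin annular neighbourhood of $\Gamma_l$ in $\mathbb S^2$. If $m_l\ge1$, it contains exactly $m_l$ components of $\partial M$, all contractible in it. If $m_l=0$, it contains two, both noncontractible. This proves Theorem 1.3(1).

**Index and nullity.** The form $\mathcal B=D^2\mathcal A(u_x)$ is the second variation of $M$. For $x'$ near $x$, write $M_{x'}=N_x(u')$. Let $H_1\subset H^1(N)$ be spanned by the $D$ derivatives of $u'$ with respect to $x'$ at $x$ and by the three functions induced by rotations.

The proof of Proposition 4.4 shows that the matrix of the $Z_j$ on these $D+3$ functions is block triangular and invertible. Hence $H^1(N)=H_0\oplus H_1$.

Differentiate (4.10) with respect to $x'$ at $x$, where $\gamma=0$. This shows that $\mathcal B(\partial_{x'}u',\cdot)$ is a linear combination of the $Z_j$, so it vanishes on $H_0$. The rotations lie in $\ker\mathcal B$. Thus the splitting is $\mathcal B$-orthogonal.

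On the span of the derivatives $\partial_{x'}u'$, the form $\mathcal B$ is the Hessian of $\Psi$ at its maximum. So $\mathcal B\le0$ on $H_1$. By Proposition 4.2,
$$\operatorname{ind}(M)+\operatorname{nul}(M)=n+\operatorname{ind}(\Sigma)+D+3 ,$$
which is Theorem 1.3(2).

## 6 Asymmetry and area

**Area.** By (4.9), the difference $2\operatorname{area}(\Sigma)-\operatorname{area}(M)$ lies between $\tau^2$ and $2\tau^2$. Since $\tau^2=\rho^{8/3}$, Theorem 1.3(3) follows from (2.5).

**Asymmetry.** The next statement includes Theorem 1.3(4) and so completes the proof of that theorem.

**Proposition 6.1.** *Let $M$ and $M'$ be doublings of $\Sigma$ as constructed above, with sufficiently many necks. If they are congruent, then a symmetry of $\Sigma$ carries the labelling of $M$ to that of $M'$. If $M$ has a nontrivial symmetry, then a nontrivial symmetry of $\Sigma$ preserves the labelling of $M$.*

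*Proof.* It suffices to consider sequences $R_jM_j=M_j'$, with $R_j\in\mathrm O(3)$, along which the numbers of necks tend to infinity. A subsequence of $R_j$ converges to some $R$, and $R\Sigma=\Sigma$ by Hausdorff convergence. By Section 5, the label of $\Gamma_l$ is the number of boundary components which lie in a thin neighbourhood of $\Gamma_l$ and are contractible there. So $R$ matches the labellings for large $j$.

If $M_j'=M_j$ and $R_j\ne\mathrm{Id}$, first replace $R_j$ by a power with $\|R_j-\mathrm{Id}\|\ge1$. Then $R\ne\mathrm{Id}$. ∎

**The tetrahedral surface.** We use two known results.

- There is an embedded free boundary minimal surface $\Sigma_T$ of genus zero with four boundary components and area less than $4\pi$ which is invariant under the full symmetry group $G\cong S_4$ of a regular tetrahedron [KKMS, Theorems 1.3 and 9.15]; see also [Ket, Theorem 1.3].
- An embedded free boundary minimal surface of genus zero with $b\ge3$ boundary components has index at most $3b-3$. If equality holds, its nullity is $3$ [PSW, Theorem 1.3]. This result is not computer-assisted.

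Tran [Tr, Theorem on polyhedral symmetry] proved that polyhedral symmetry forces index at least $7$. We need the sharp value for $\Sigma_T$, which we obtain by comparing mixed boundary problems in the manner of Montiel and Ros [MR].

**Lemma 6.2.** *The surface $\Sigma_T$ has index $9$ and nullity $3$. The only symmetry which preserves each of its boundary components is the identity.*

*Proof.* By [KuM, Corollary 4.2] and [CG, Proposition 2.1], radial projection identifies $\Sigma_T$ with $\mathbb S^2$ minus four disjoint discs. The stabiliser in $G$ of each disc has order at least six and fixes a point of that disc. So, in suitable Cartesian coordinates $(X_1,X_2,X_3)$, the discs contain the vertex directions $(1,1,1)$, $(1,-1,-1)$, $(-1,1,-1)$ and $(-1,-1,1)$.

A disc cannot meet the mirror of a reflection which does not preserve it. Hence each disc lies in the open hemisphere around its vertex, and its centroid is a positive multiple of that vertex. A symmetry which preserves all four discs fixes these centroids, so it is the identity.

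Let $S_\pm\in G$ be the reflections in the planes $\{X_1=\pm X_2\}$. The wedge $\Sigma_T\cap\{X_1>|X_2|\}$ projects to a lune with one half-disc removed from each side, so it is connected. It is preserved by the half-turn $S\in G$ about the first axis.

The rotations about the third axis induce a nonzero element of $\ker Q$ which is odd under $S_+$, $S_-$ and $S$. So the problem on the wedge with Dirichlet conditions on both mirrors has a sign-changing null function. Its eigenvalues therefore satisfy $\lambda_1<0$ and $\lambda_2\le0$. If one Dirichlet condition is replaced by the Neumann condition, unique continuation gives $\lambda_2<0$.

Decompose the negative eigenspace $\mathcal N$ of $Q$ into irreducible representations of $S_4$. These have dimensions $1,1,2,3,3$. The half-turns $S$ and $S_+S_-$ generate the Klein four-group, which acts trivially exactly in the first three. We find the following components.

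- The first eigenfunction of $Q$ spans a trivial representation.
- The first Dirichlet eigenfunction of the wedge extends to an element of $\mathcal N$ which is invariant under the Klein group and odd under $S_\pm$. It does not vanish on the other mirrors crossing the wedge, so it does not transform by the sign character. Hence $\mathcal N$ contains the two-dimensional representation.
- The functions in $\mathcal N$ which are odd under $S_+$ and even under $S_-$ form a space of dimension at least two. Each three-dimensional representation contributes one dimension to this space, and the others contribute none. Hence $\mathcal N$ contains at least two three-dimensional representations.

Thus $\operatorname{ind}(\Sigma_T)\ge1+2+6=9$, and the quoted index bound with $b=4$ completes the proof. ∎

**Proof of Theorem 1.1.** We apply Theorem 1.3 to $\Sigma_T$, which is nondegenerate by Lemma 6.2.

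If $b\ge10$, let $p=g-3$ and choose labels
$$\lfloor b/10\rfloor\le m_1<m_2<m_3<m_4,\qquad m_1+m_2+m_3+m_4=b.$$
There are at least $cb^3$ such choices. If $b=8$ or $b=9$, let $p=g-2$ and use the labels $(0,1,2,3)$ or $(0,1,2,4)$, respectively.

In all cases $n$ is large when $g+b$ is large. Moreover $\ell\ge n^{1/4}$, because if $p<n^{1/4}$, then $b\ge n/2$ and so $m_1\ge n^{1/2}$.

By Theorem 1.3(1), the resulting surfaces have genus $g$ and $b$ boundary components. The four labels are distinct, so Lemma 6.2 and Theorem 1.3(4) show that their symmetry groups are trivial. By Proposition 6.1, different sets of labels give non-congruent surfaces. Their areas are less than $2\operatorname{area}(\Sigma_T)<8\pi$. Finally, for $b\ge10$, Theorem 1.3(2) gives
$$\operatorname{ind}(M)+\operatorname{nul}(M)=9+3+3(g-3)+2b=3g+2b+3.\qquad∎$$

## References

[CFS] A. Carlotto, G. Franz and M. B. Schulz, *Free boundary minimal surfaces with connected boundary and arbitrary genus*, Camb. J. Math. **10** (2022), 835–857.

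[CSW] A. Carlotto, M. B. Schulz and D. Wiygul, *Disc stackings and their Morse index*, Adv. Nonlinear Stud. **25** (2025), 756–806.

[CG] O. Chodosh and M. Gianocca, *Free boundary minimal surfaces of genus zero*, arXiv:2609.13054.

[CS] A. C.-P. Chu and D. Stern, *Minimal surface doublings and electrostatics for Schrödinger operators*, arXiv:2509.18630.

[FPZ] A. Folha, F. Pacard and T. Zolotareva, *Free boundary minimal surfaces in the unit 3-ball*, Manuscripta Math. **154** (2017), 359–409.

[FS] A. Fraser and R. Schoen, *Sharp eigenvalue bounds and minimal surfaces in the ball*, Invent. Math. **203** (2016), 823–890.

[Kap] N. Kapouleas, *Minimal surfaces in the round three-sphere by doubling the equatorial two-sphere, I*, J. Differential Geom. **106** (2017), 393–449.

[KM] N. Kapouleas and P. McGrath, *Generalizing the linearized doubling approach, I: General theory and new minimal surfaces and self-shrinkers*, Camb. J. Math. **11** (2023), 299–439.

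[KY] N. Kapouleas and S.-D. Yang, *Minimal surfaces in the three-sphere by doubling the Clifford torus*, Amer. J. Math. **132** (2010), 257–295.

[KKMS] M. Karpukhin, R. Kusner, P. McGrath and D. Stern, *Embedded minimal surfaces in $\mathbb S^3$ and $\mathbb B^3$ via equivariant eigenvalue optimization*, arXiv:2402.13121.

[KMS] M. Karpukhin, P. McGrath and D. Stern, *Large topology asymptotics for spectrally extremal minimal surfaces in $\mathbb B^3$ and $\mathbb S^3$*, arXiv:2502.10225.

[Ket] D. Ketover, *Free boundary minimal surfaces of unbounded genus*, arXiv:1612.08691.

[KuM] R. Kusner and P. McGrath, *On Steklov eigenspaces for free boundary minimal surfaces in the unit ball*, Amer. J. Math. **146** (2024), 1275–1293.

[MR] S. Montiel and A. Ros, *Schrödinger operators associated to a holomorphic map*, in: Global Differential Geometry and Global Analysis, Lecture Notes in Math. **1481**, Springer, 1991, 147–174.

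[PSW] D. Platt, M. B. Schulz and A. Wood, *Free boundary minimal surface in the unit ball with trivial symmetry group*, arXiv:2611.36108.

[Tr] H. Tran, *The Morse index of prismatic free boundary minimal surfaces in the unit ball*, arXiv:2610.02078.
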